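\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\hgt}{ht}
\DeclareMathOperator{\coker}{coker}
\DeclareMathOperator{\Sym}{Sym}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newtheorem{prop}{Proposition}[section]
\newtheorem{thm}[prop]{Theorem}
\newtheorem{cor}[prop]{Corollary}
\newtheorem{lem}[prop]{Lemma}
\theoremstyle{definition}
\newtheorem*{defn}{Definition}
\newtheorem*{rem}{Remark}
\numberwithin{equation}{section}

\title{Root numbers of odd degree hyperelliptic curves}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{11G40 (primary), 11G05, 11G30, 11N32 (secondary)}

\begin{document}

\begin{abstract}
Order the integer polynomials $f$ of a given odd degree $n\geq 3$ by a weighted height, which may be taken arbitrarily close to the naive height. We prove that the root number of the Jacobian of $y^2=f(x)$ is equidistributed, and so is the parity of its $2^\infty$-Selmer rank. For $n=3$ the family contains every elliptic curve over $\Q$.
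\end{abstract}

\maketitle

\section{Introduction}

The root number of an abelian variety $A$ over $\Q$ is the product
\[
W(A)=\prod_v w_v(A)\in\{\pm1\}
\]
of its local root numbers. It is the conjectural sign in the functional equation of $L(A,s)$. It should also equal $(-1)^{\rk_2A}$, where $\rk_2A$ is the corank of the $2^\infty$-Selmer group.

Fix an odd integer $n\geq3$. Let
\[
f(x,z)=c_0x^n+c_1x^{n-1}z+\dots+c_nz^n
\]
be an integral binary form, with discriminant $D(f)$. If $c_0D(f)\neq0$, then $y^2=f(x,1)$ defines a curve $C_f$ of genus $(n-1)/2$, with Jacobian $J_f$. Every elliptic curve over $\Q$ arises in this way, as does every hyperelliptic curve with a rational Weierstrass point. Throughout the paper, $\eps(f)$ stands for either one of the two signs
\[
W(J_f),\qquad (-1)^{\rk_2J_f}.
\]
We do not assume that they are equal. We put $\eps(f)=0$ if $c_0D(f)=0$.

For $0\leq\theta<1/n$, let $\hgt_\theta(f)=\max_i|c_i|^{1/(1-i\theta)}$. Thus $\hgt_0$ is the naive height. One expects that
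\begin{equation}\label{eq:conj}
\lim_{X\to\infty}\frac{1}{\#\{f:\hgt_\theta(f)\leq X\}}\sum_{\hgt_\theta(f)\leq X}\eps(f)=0 .
\end{equation}
This is an instance of the general conjecture that the two signs occur equally often in any family with nodal fibres; see \cite{He1} and \cite{SST}.

The obstacle is the parity problem. For $y^2=x^3+Ax+B$, the root number involves the M\"obius function of $4A^3+27B^2$ (see \cite{Yo}). For our family the same part is played by $c_0D(f)$, which has degree $2n-1$ in $n+1$ variables. Helfgott proved equidistribution in one-parameter families whose multiplicative fibres are cut out by a form of small degree \cite{He1}, and for the curves $y^2=x(x+a)(x+b)$ \cite{He2}. For complete families, the known results come from quadratic twists. Bhargava and Shankar \cite{BS} used the twist by $-1$ to find a set containing over $55\%$ of all elliptic curves on which the root number is equidistributed. T.~and V.~Dokchitser \cite[Appendix~A]{BGW} showed that each Selmer parity occurs for a positive proportion of hyperelliptic curves. To our knowledge, \eqref{eq:conj} has not been proved before for any $n$ or $\theta$.

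We prove \eqref{eq:conj}, for both signs, for every odd $n\geq 3$ and every $\theta$ with
\[
0<\theta\leq\frac1{4n^3}.
\]
In fact we show (Theorem~\ref{thm:main}) that $\eps(f)$ has average $o(1)$ over the box
\begin{equation}\label{eq:box}
|c_0|\leq X,\quad |c_1|\leq X/H,\quad\dots,\quad |c_n|\leq X/H^n
\end{equation}
whenever $H\leq X^{1/(4n^3)}$ tends to infinity, however slowly. For fixed $H$, the average is at most $O_n(H^{-1/2})+o(1)$ in absolute value. The method does not give \eqref{eq:conj} at the endpoint $\theta=0$, where we show only that each sign occurs at least a quarter of the time. Nor does it reach the usual ordering of the equations $y^2=x^3+Ax+B$. Those two cases remain open.

We never estimate the M\"obius function of the discriminant. The substitution $z\mapsto z+hx$ changes the curve $C_f$, but it preserves $D(f)$ and the Galois module $J_f[2]$. We show that the resulting change of sign is $\lambda(f(1,0)f(1,h))$, where $\lambda$ is the Liouville function, times factors that can be controlled. Cauchy's inequality then removes the unknown part of the sign. The comparison rests on a triple of curves studied by Green and Maistret \cite{GM}. Using Cauchy's inequality to reduce to $\lambda$ at two linear forms is a familiar device; it is applied to reducible cubic forms in \cite{He2}, and to random polynomials in \cite{Te} and \cite{BST}.

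Since no twisting is involved, we may impose congruence conditions, including semistability. In \S\ref{sec:local} we deduce that half of the elliptic curves in \eqref{eq:box} have odd analytic rank when $H\to\infty$. We also find $\gg N^{4/5}$ semistable elliptic curves of conductor at most $N$ with each root number.

\section{Preliminaries}

\subsection{Forms and boxes}
Let $V$ be the space of binary forms of degree $n$. The discriminant $D$ is an irreducible polynomial on $V$ of degree $2n-2$, invariant under $\mathrm{SL}_2$. We write $e=(1,0)$, so that $f(e)=c_0$.

Let $B=B(X,H)\subset V(\R)$ be the box \eqref{eq:box}. We write $|S|$ for the volume of a set $S\subset V(\R)$. Sums and counts over $f\in S$ are over integral forms. We always assume that
\[
1\leq H\leq X^{\delta},\qquad \delta=1/(4n^3).
\]
Then every side of $B$ has length at least $2X^{1/2}$. Since $\delta n(n+1)/2\leq1/(6n)$, we also have
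\begin{equation}\label{eq:vol}
|B|\geq X^{n+1-1/(6n)}.
\end{equation}

All implied constants may depend on $n$. The symbol $o(1)$ refers to $X\to\infty$. It is uniform in $H$, and in the convex sets $R$ and weights $\omega$ that appear below, but it may depend on the other parameters. For example, let $q$ be fixed and let $R\subset B$ be convex. Each residue class of $V(\Z)$ modulo $q$ then contains
\begin{equation}\label{eq:count}
q^{-n-1}|R|+o(|B|)
\end{equation}
forms in $R$.

\subsection{Square divisors}

\begin{lem}\label{lem:sieve}
Let $\Pi$ be the product of $D$ with one nonzero integral linear form on $V$, or with two non-proportional ones. Let $M\geq2$. The number of $f\in B$ such that $p^2\mid\Pi(f)$ for some prime $p>M$ is at most
\[
\bigl(O_\Pi(1/M)+o(1)\bigr)|B| .
\]
\end{lem}

\begin{proof}
The polynomial $\Pi$ has no repeated factor. Hence it has $O(p^n)$ zeros modulo $p$, of which $O(p^{n-1})$ are singular, and so it has $O(p^{2n})$ zeros modulo $p^2$. If $p\leq X^{1/4}$, then $p^2$ is smaller than every side of $B$, and $p^2\mid\Pi(f)$ for $O(|B|/p^2)$ forms $f\in B$. The primes $M<p\leq X^{1/4}$ therefore contribute $O(|B|/M)$.

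For $p>X^{1/4}$ we count in the whole cube $B(X,1)$. There are three cases.
\begin{enumerate}
\item If $p^2$ divides a linear factor of $\Pi$, a direct count gives $O(X^{n+3/4})$ forms.
\item If $p$ divides two of the factors of $\Pi$, then $f$ reduces modulo $p$ into a fixed subscheme of codimension $2$. The geometric sieve \cite[Theorem~3.3]{Bh} gives $O(X^{n+3/4})$ forms.
\item For the condition $p^2\mid D(f)$ we use the tail estimate of Bhargava, Shankar and Wang \cite[Theorem~5(a),(b)]{BSW}. For odd $n$, it bounds the number of $f\in B(X,1)$ with $p^2\mid D(f)$ for some prime $p>Y$ by
\[
O_\kappa\bigl(X^{n+1+\kappa}/Y+X^{n+1-1/(5n)+\kappa}\bigr)\qquad(\kappa>0).
\]
We take $Y=X^{1/4}$.
\end{enumerate}
By \eqref{eq:vol}, all three counts are $o(|B|)$.
\end{proof}

The forms with $\Pi(f)=0$ are among those counted in the lemma.

\subsection{The Liouville function in short progressions}
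We put $\lambda(m)=\prod_p(-1)^{v_p(m)}$ for $m\neq0$, and $\lambda(0)=0$.

\begin{lem}\label{lem:mr}
Let $d\geq1$ and $L\geq16$ be integers. Then
\[
\limsup_{X\to\infty}\frac1X\sum_{|a|\leq X}\Bigl|\frac1L\sum_{l=1}^L\lambda(a+ld)\Bigr|\ll d\,\frac{\log\log L}{\log L}.
\]
\end{lem}

\begin{proof}
Matom\"aki, Radziwi{\l}{\l} and Tao \cite[Theorem~1.3]{MRT} proved that, uniformly in $\alpha\in\R$ and $10\leq Y\leq X$,
\[
\int_0^X\Bigl|\sum_{x\leq m\leq x+Y}\lambda(m)e^{2\pi i\alpha m}\Bigr|\,dx\ll\Bigl(\frac{\log\log Y}{\log Y}+\frac1{(\log X)^{1/700}}\Bigr)XY .
\]
Take $Y=Ld$, and detect the condition $m\equiv a\pmod d$ by additive characters. Negative $a$ are covered because $\lambda$ is even.
\end{proof}

\subsection{Curves with nodes}
A curve of genus $g$ is \emph{deficient} at a place $v$ if it has no $\Q_v$-rational divisor of degree $g-1$. For a curve $C$ over $\Q_p$, we write $w_p(C)$ and $t_p(C)$ for the local root number and the Tamagawa number of its Jacobian. The valuation $v_p$ is extended to $\overline{\Q}_p$ with $v_p(p)=1$.

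\begin{lem}\label{lem:node}
Let $p$ be odd. Let $F\in\Z_p[x,z]$ be a separable form of even degree at least $4$. Suppose that $F$ modulo $p$ has a simple root and has no root of multiplicity greater than $2$. Let $C$ be the curve $y^2=F$. Then $C$ is not deficient at $p$, and the following hold.
\begin{enumerate}
\item[(a)] If $F$ has no double root modulo $p$, then $w_p(C)=t_p(C)=1$.
\item[(b)] If there is exactly one double root, and $F(x,1)\equiv(x-\alpha)^2F_1(x)\pmod p$, then $w_p(C)=-\bigl(\frac{F_1(\alpha)}p\bigr)$.
\item[(c)] If every double root lifts to two roots whose difference has valuation $1/2$, then $t_p(C)=1$.
\item[(d)] If there is exactly one double root, and it lifts to two roots whose difference has valuation $1$, then $t_p(C)=2$.
\end{enumerate}
\end{lem}

\begin{proof}
The equation $y^2=F$ defines a semistable model. Its special fibre is geometrically integral, because there is a simple root, and it has one node for each double root. By Weil's bound, this fibre has smooth points over all sufficiently large extensions of $\mathbb F_p$. By Hensel's lemma, $C$ has points over extensions of coprime degrees. So it has a divisor of degree $1$ and is not deficient. Part (a) is the case of good reduction.

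The local root number of a semistable abelian variety is $(-1)^k$, where $k$ is the rank of the maximal split torus in its reduction \cite[Proposition~3.23]{DD1}. In (b) the toric part has dimension $1$. It is split exactly when the two branches at the node are rational, that is, when $F_1(\alpha)$ is a square.

The thickness of a node is twice the valuation of the difference of the corresponding roots. In (c) the model is thus regular, with integral special fibre, and the component group is trivial. In (d) one blow-up gives a regular model with two components meeting at two points. The component group is then $\Z/2\Z$, on which Frobenius acts trivially. For the computation of component groups, see \cite[\S9.6]{BLR}.
\end{proof}

\subsection{Isogenies and Selmer ranks}
Let $A$ and $A'$ be products of Jacobians over $\Q$, with their principal polarizations. Let $\phi:A\to A'$ be an isogeny with $\phi^t\phi=[2]$, and let $\phi_v$ be the induced map on $\Q_v$-points. Put
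\[
z_v=\frac{\#\coker\phi_v}{\#\ker\phi_v}\in2^{\Z}.
\]
Let $m_v$ be the number of curves deficient at $v$, among those whose Jacobians make up $A$ and $A'$. Then
\begin{equation}\label{eq:isog}
(-1)^{\rk_2A}=\prod_v(-1)^{m_v+v_2(z_v)} .
\end{equation}
See \cite[\S3]{DM} and \cite[Appendix~A]{GM}. The formula is unconditional. It combines the isogeny formula of \cite[Theorem~4.3]{DD2} with \cite[Theorem~8 and Corollary~12]{PS}. By the latter, the $2$-primary Tate--Shafarevich group of a Jacobian, modulo its divisible part, has non-square order exactly when the number of deficient places is odd.

For odd $p$, the degree of $\phi$ is prime to $p$. Hence $z_p$ is the Tamagawa number of $A'$ divided by that of $A$ \cite[Lemma~3.8]{Sc}.

\section{The product of the signs of two curves}\label{sec:two}

Let $U$ be the variety of polynomials $r(s)=r_ns^n+\dots+r_0$ with $r_0r_n\Delta\neq0$, where $\Delta$ is the discriminant of $r$. Following \cite{GM}, we attach to $r\in U$ the three curves
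\[
C':y^2=r(s),\qquad C'':y^2=s\,r(s),\qquad \widetilde C:y^2=r(u^2).
\]
The first two have genus $(n-1)/2$, and the third has genus $n-1$. We write $\eps(C')$ and $\eps(C'')$ for the chosen sign of the Jacobians of $C'$ and $C''$.

\begin{prop}\label{prop:two}
For each of the two choices of $\eps$, there are locally constant functions $\psi_v:U(\Q_v)\to\{\pm1\}$ with the following properties.
\begin{enumerate}
\item[(a)] If $r\in U(\Q)$, then $\eps(C')\eps(C'')=\prod_v\psi_v(r)$.
\item[(b)] If $p$ is odd, $r\in\Z_p[s]$ and $p^2\nmid r_0r_n\Delta$, then $\psi_p(r)=(-1)^{v_p(r_0r_n)}$.
\end{enumerate}
\end{prop}

\begin{proof}
\emph{The definition for root numbers.} Let $\rho$ be the class of $s$ in the \'etale algebra $\Q_v[s]/(r)$. Both $\rho$ and $r'(\rho)$ are invertible. Let $\eta_v(r)$ be the product of the quadratic Hilbert symbols $(\rho,r'(\rho))$ over the field factors of this algebra. For $r\in U(\Q)$, Hilbert reciprocity in the factors of $\Q[s]/(r)$ gives $\prod_v\eta_v(r)=1$. Hence (a) holds with
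\begin{equation}\label{eq:psiW}
\psi_v(r)=w_v(C')\,w_v(C'')\,\eta_v(r).
\end{equation}

\emph{The definition for Selmer ranks.} Let $J'$, $J''$ and $\widetilde J$ be the three Jacobians. We have double covers
\begin{align*}
\pi'&:\widetilde C\to C',&(u,y)&\mapsto(u^2,y),\\
\pi''&:\widetilde C\to C'',&(u,y)&\mapsto(u^2,uy).
\end{align*}
Put $\phi=\pi'^*+\pi''^*:J'\times J''\to\widetilde J$. We have $\pi'_*\pi'^*=[2]$ and $\pi''_*\pi''^*=[2]$. The maps $\pi'_*\pi''^*$ and $\pi''_*\pi'^*$ vanish, since they factor through the Jacobian of the $s$-line. Thus $\phi^t\phi=[2]$, and $\phi$ is an isogeny because the dimensions agree. By \eqref{eq:isog}, property (a) holds with
\begin{equation}\label{eq:psiS}
\psi_v(r)=(-1)^{m_v+v_2(z_v)} .
\end{equation}
The curves $C'$ and $C''$ have rational points. So $m_v$ is $1$ if $\widetilde C$ is deficient at $v$, and $0$ otherwise.

\emph{Local constancy.} The three curves form smooth proper families over $U$. For $\ell\neq p$, Kisin's theorem \cite{Ki} shows that the $\ell$-adic representations attached to their Jacobians over $\Q_p$ are locally constant up to isomorphism. Hence the $w_p$ are locally constant. The $w_\infty$ depend only on the genus. The algebra $\Q_v[s]/(r)$ is locally constant, and under a local trivialization $\rho$ and $r'(\rho)$ vary continuously. Since squares form an open subgroup, $\eta_v$ is locally constant. This deals with \eqref{eq:psiW}.

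For \eqref{eq:psiS}, recall that a smooth proper morphism induces a proper submersion on $\Q_v$-points. The curve $\widetilde C$ has even genus $n-1$ and a divisor of degree $2$. By Riemann--Roch, it is deficient exactly when $\Sym^n\widetilde C$ has no $\Q_v$-point. The image of a proper submersion is open and closed, so $m_v$ is locally constant.

Next choose, locally on $U$, a nowhere vanishing invariant differential $\Omega$ of top degree on $\widetilde J$. Then
\[
\int_{\widetilde J(\Q_v)}|\Omega|_v=z_v\int_{(J'\times J'')(\Q_v)}|\phi^*\Omega|_v .
\]
Both integrals are positive and vary continuously with $r$. As $z_v\in2^\Z$, it is locally constant too.

\emph{Proof of} (b). In each case below, Lemma~\ref{lem:node} applies to all three curves. So $m_p=0$, and \eqref{eq:psiS} is $-1$ raised to the $2$-adic valuation of
\[
z_p=\frac{t_p(\widetilde C)}{t_p(C')\,t_p(C'')}.
\]
We also use that the Hilbert symbol of two units is trivial in odd residue characteristic.

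Suppose that $p\nmid r_0r_n\Delta$. All three curves have good reduction, and $\eta_p=1$. Both versions of $\psi_p$ equal $1$.

Suppose that $v_p(\Delta)=1$, so that $p\nmid r_0r_n$. Modulo $p$ we have $r=(s-\alpha)^2r_*(s)$, where $\alpha\neq0$ and $(s-\alpha)r_*(s)$ is separable. The two roots of $r$ above $\alpha$ have a difference of valuation $1/2$. By Lemma~\ref{lem:node}(b),
\[
w_p(C')\,w_p(C'')=\Bigl(\frac{r_*(\alpha)}p\Bigr)\Bigl(\frac{\alpha r_*(\alpha)}p\Bigr)=\Bigl(\frac\alpha p\Bigr).
\]
These two roots give a ramified quadratic factor of $\Q_p[s]/(r)$. In it, $r'(\rho)$ is a uniformizer and $\rho$ is a unit with residue $\alpha$. In the other factors both elements are units. Hence $\eta_p=\bigl(\frac\alpha p\bigr)$, and \eqref{eq:psiW} equals $1$. The polynomial $r(u^2)$ has two double roots $\pm\sqrt\alpha$ modulo $p$, and each lifts to two roots whose difference has valuation $1/2$. By Lemma~\ref{lem:node}(c), all three Tamagawa numbers are $1$. So \eqref{eq:psiS} equals $1$.

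Suppose that $v_p(r_0)=1$, so that $p\nmid r_n\Delta$. Then $r$ has a root $\rho_0\in p\Z_p^\times$, and its other roots are units. The curve $C'$ has good reduction. The polynomial $s\,r(s)$ has a single double root modulo $p$, which lifts to $0$ and $\rho_0$. Therefore
\[
w_p(C'')=-\Bigl(\frac{r'(0)}p\Bigr),\qquad t_p(C'')=2,\qquad \eta_p=(\rho_0,r'(\rho_0))=\Bigl(\frac{r'(0)}p\Bigr).
\]
The only double root of $r(u^2)$ modulo $p$ lifts to $\pm\sqrt{\rho_0}$, so $t_p(\widetilde C)=1$. Both versions of $\psi_p$ equal $-1$.

Finally suppose that $v_p(r_n)=1$. Replace $r$ by $r^\vee(s)=s^nr(1/s)$. This exchanges $r_0$ with $r_n$ and, since $n$ is odd, $C'$ with $C''$. It preserves $\Delta$ and $\widetilde C$. It also preserves $\eta_p$, because
\[
(r^\vee)'(\rho^{-1})=-\rho^{2-n}r'(\rho),
\]
the exponent $2-n$ is odd, and $(\rho,-\rho)=1$. We are thus back in the previous case.
\end{proof}

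\begin{rem}
Green and Maistret \cite[Conjecture~A.9]{GM} predict an exact relation, at every place, between the local root numbers and the terms \eqref{eq:psiS}. We need no such relation. At the primes not covered by (b), local constancy will suffice.
\end{rem}

\section{The average of the sign over a skew box}\label{sec:box}

The group $\mathrm{SL}_2(\Z)$ acts on forms by $f\mapsto f\circ\gamma$. This action changes the curve $C_f$, since it does not move the branch point at infinity along with the roots of $f$.

\begin{prop}\label{prop:corr}
Fix $\gamma\in\mathrm{SL}_2(\Z)$ with $\gamma e\neq\pm e$. For every convex set $R\subset B$,
\[
\sum_{f\in R}\eps(f)\,\eps(f\circ\gamma)=o(|B|).
\]
\end{prop}

\begin{proof}
Put $Q=\gamma e$, $h=\det(e,Q)\neq0$ and $\Pi(f)=f(e)f(Q)D(f)$. Assume for now that $\Pi(f)\neq0$. In a homogeneous variable $w=(x,z)$, the curve $C_f$ is $y^2=\det(e,w)f(w)$. After the substitution $w\mapsto\gamma^{-1}w$, the curve $C_{f\circ\gamma}$ is $y^2=\det(Q,w)f(w)$. Set $w=Q-se$. Then $\det(e,w)=h$ and $\det(Q,w)=hs$. So $C_f$ and $C_{f\circ\gamma}$ are the curves $C'$ and $C''$ of \S\ref{sec:two} for the polynomial
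\[
r_f(s)=h\,f(Q-se).
\]
Its leading coefficient is $-hf(e)$, its constant term is $hf(Q)$, and its discriminant is $h^{(n-1)(n+2)}D(f)$.

Fix $M>\max(2,|h|)$. Suppose that $p^2\nmid\Pi(f)$ for all primes $p>M$. Then Proposition~\ref{prop:two} gives
\begin{equation}\label{eq:prod}
\eps(f)\,\eps(f\circ\gamma)=\lambda(f(e))\,\lambda(f(Q))\,\psi_\infty(r_f)\prod_{p\leq M}\xi_p(f),
\end{equation}
where
\[
\xi_p(f)=(-1)^{v_p(f(e)f(Q))}\psi_p(r_f).
\]
By Lemma~\ref{lem:sieve}, this applies to all but $(O(1/M)+o(1))|B|$ forms in $B$. Here and below, implied constants may depend on $\gamma$.

The function $\xi_p$ is locally constant on the set of $f\in V(\Z_p)$ with $\Pi(f)\neq0$. This set is open and has full measure. Hence there are an integer $q\geq1$ and a function $\xi:V(\Z/q\Z)\to\{\pm1\}$ such that $\prod_{p\leq M}\xi_p=\xi$ outside a union of residue classes modulo $q$ of density at most $1/M$. By \eqref{eq:count} and \eqref{eq:prod}, our sum equals
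\begin{equation}\label{eq:T}
T+\bigl(O(1/M)+o(1)\bigr)|B|,\qquad
T=\sum_{\substack{f\in R\\ \Pi(f)\neq0}}\lambda(f(e))\,\lambda(f(Q))\,\psi_\infty(r_f)\,\xi(f).
\end{equation}

Let $E(w)=\pm\det(Q,w)^n$, with the sign chosen so that $E(e)>0$. Call a coset of $\Z qE$ in $V(\Z)$ a \emph{line}. Since $E(Q)=0$, both $\lambda(f(Q))$ and $\xi(f)$ are constant on each line. Meanwhile $c_0=f(e)$ runs through a progression of difference $d=qE(e)$. A line that meets $B$ has $\gg_qX^{1/2}$ points in $2B$. So there are $O_q(|B|X^{-1/2})$ such lines.

A line on which $\Pi$ vanishes identically contributes nothing to $T$. On the real line through any other, $\Pi$ has at most $2n$ zeros, and $\psi_\infty(r_f)$ is constant on each interval that they leave. Since $R$ is convex, the terms of $T$ on this line fall into at most $2n+1$ runs of consecutive points, on each of which only $\lambda(c_0)$ varies. For any such run $I$ and any integer $L\geq16$,
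\[
\sum_{f\in I}\lambda(c_0)=\sum_{f\in I}\frac1L\sum_{l=1}^L\lambda(c_0+ld)+O(L).
\]
Each value of $c_0$ is taken by $O(|B|/X)$ forms in $B$. Summing over the runs, we get
\[
T\ll\frac{|B|}X\sum_{|a|\leq X}\Bigl|\frac1L\sum_{l=1}^L\lambda(a+ld)\Bigr|+O_q\bigl(L|B|X^{-1/2}\bigr).
\]
Now let $X\to\infty$ and then $L\to\infty$. Lemma~\ref{lem:mr} shows that $T=o(|B|)$ for each fixed $M$. Letting $M\to\infty$ in \eqref{eq:T} completes the proof.
\end{proof}

For $h\in\Z$, write $f_h(x,z)=f(x,z+hx)$. This is $f\circ\gamma$ for a matrix with $\gamma e=(1,h)$. The point of the skew box is that it is stable, up to a bounded dilation, under many of these substitutions.

\begin{thm}\label{thm:main}
Fix positive integers $q$ and $K$, and suppose that $qK\leq H\leq X^\delta$. Let $R\subset B(X,H)$ be convex. Let $\omega:V(\Z)\to\mathbb C$ satisfy $|\omega(f)|\leq1$ and $\omega(f_q)=\omega(f)$ for all $f$. Then
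\[
\Bigl|\sum_{f\in R}\omega(f)\,\eps(f)\Bigr|\leq\Bigl(\frac{2^{n(n+1)/2}}{\sqrt K}+o(1)\Bigr)|B| .
\]
In particular, the sum is $o(|B|)$ if $H\to\infty$ with $X$, and \eqref{eq:conj} holds for $0<\theta\leq\delta$.
\end{thm}

\begin{proof}
Let $f\in B$ and $|h|\leq H$. The coefficient of $x^{n-i}z^i$ in $f_h$ satisfies
\[
\Bigl|\sum_{k=i}^n\binom ki c_kh^{k-i}\Bigr|\leq\binom{n+1}{i+1}XH^{-i}\leq2^nXH^{-i}.
\]
Hence $f_h$ lies in $B^+=B(2^nX,H)$.

Call the sum $S$. Each map $f\mapsto f_{jq}$ permutes $V(\Z)$ and preserves $\omega$. Therefore
\[
S=\frac1K\sum_{f\in V(\Z)}\omega(f)\sum_{j=0}^{K-1}1_R(f_{jq})\,\eps(f_{jq}).
\]
Since $f=(f_{jq})_{-jq}$, the inner sum vanishes unless $f\in B^+$. The box $B^+$ contains $(2^{n(n+1)}+o(1))|B|$ integral forms. By Cauchy's inequality,
\[
|S|^2\leq\frac{(2^{n(n+1)}+o(1))|B|}{K^2}\sum_{0\leq j,k<K}S_{(k-j)q},
\qquad
S_h=\sum_{\substack{f\in R\\ f_h\in R}}\eps(f)\,\eps(f_h).
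\]
The $K$ terms with $j=k$ are each at most $(1+o(1))|B|$. For $h\neq0$, the sum $S_h$ runs over a convex subset of $B$, and is $o(|B|)$ by Proposition~\ref{prop:corr}. Only finitely many values of $h$ occur, so the inequality follows.

If $H\to\infty$, we may take $K$ arbitrarily large. Finally, the forms with $\hgt_\theta(f)\leq X$ are exactly those in $B(X,X^\theta)$.
\end{proof}

\begin{rem}
Since $f_q\equiv f\pmod q$, the weight $\omega$ may be any function of $f$ modulo $q$ bounded by $1$. It may also depend in an arbitrary way on the $\mathrm{SL}_2(\Z)$-class of $f$. So, when $H\to\infty$, the sign is uncorrelated with every bounded function of $D(f)$, of the Galois module $J_f[2]$, or of the class group of $\Q[x]/(f(x,1))$.
\end{rem}

\section{Local conditions. Elliptic curves}\label{sec:local}

\begin{defn}
For every prime $p$, let $\Sigma_p\subset V(\Z_p)$ have positive measure $\mu_p$ and a boundary of measure zero. Suppose that, for all large $p$, the set $\Sigma_p$ contains every $f$ with $p^2\nmid c_0D(f)$. We call
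\[
\mathcal F=\{f\in V(\Z):f\in\Sigma_p\text{ for all }p\}
\]
a \emph{large family}, and $\mu=\prod_p\mu_p$ its density.
\end{defn}

We have $\mu>0$, since $\mu_p=1-O(p^{-2})$ for large $p$.

\begin{thm}\label{thm:large}
Let $\mathcal F$ be a large family of density $\mu$, and let $\kappa>0$. There are $H_0$ and $X_0$ with the following property. For $X\geq X_0$, $H_0\leq H\leq X^\delta$, any convex set $R\subset B(X,H)$ and either value $\sigma=\pm1$,
\[
\Bigl|\#\{f\in\mathcal F\cap R:\eps(f)=\sigma\}-\frac\mu2|R|\Bigr|\leq\kappa|B| .
\]
\end{thm}

\begin{proof}
Let $M$ be a large integer. We approximate the sets $\Sigma_p$ with $p\leq M$ by unions of residue classes, and apply Lemma~\ref{lem:sieve} to the primes $p>M$. This gives a union of residue classes to some modulus $q$, of density $\mu+O(1/M)$, whose indicator $\omega$ agrees with that of $\mathcal F$ on all but $(O(1/M)+o(1))|B|$ forms in $B$.

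Suppose that $H\geq qM^2$. By \eqref{eq:count}, and by Theorem~\ref{thm:main} with $K=M^2$,
\[
\sum_{f\in R}\omega(f)\,\frac{1+\sigma\eps(f)}2=\frac\mu2|R|+\bigl(O(1/M)+o(1)\bigr)|B| .
\]
Only $o(|B|)$ forms in $B$ have $\eps(f)=0$. It remains to choose $M$ large in terms of $\kappa$.
\end{proof}

For the naive height we obtain the following weaker statement.

\begin{cor}\label{cor:naive}
Order the integral forms of degree $n$ by $\max_i|c_i|$. Each of the values $\pm1$ is taken by $\eps$ on a set of lower density at least $1/4$. Each is also taken on a subset of positive lower density of every large family.
\end{cor}

\begin{proof}
Let $\gamma(x,z)=(-z,x)$. The map $f\mapsto f\circ\gamma$ preserves the cube $B=B(X,1)$. By Proposition~\ref{prop:corr}, we have $\eps(f)=-\eps(f\circ\gamma)$ for $(\frac12+o(1))|B|$ forms in $B$. Hence
\[
\Bigl|\sum_{f\in B}\eps(f)\Bigr|\leq\frac12\sum_{f\in B}|\eps(f)+\eps(f\circ\gamma)|\leq\Bigl(\frac12+o(1)\Bigr)|B|,
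\]
which gives the first assertion.

For the second, apply Theorem~\ref{thm:large} with $\kappa=\mu/4$ and $R=B(X,H_0)$. This box fills a fixed proportion of the cube.
\end{proof}

Now let $n=3$. By modularity, $W(J_f)$ is the sign of the functional equation of the elliptic curve $C_f$. Theorem~\ref{thm:large} thus shows that, in any large family ordered by $\hgt_\theta$ with $0<\theta\leq1/108$, exactly half of the curves
\[
y^2=c_0x^3+c_1x^2+c_2x+c_3
\]
have odd analytic rank.

We end with a count by conductor. For comparison, the number of all elliptic curves of conductor at most $N$ is expected to be of order $N^{5/6}$ \cite{Wa}.

\begin{cor}\label{cor:cond}
Let $\sigma=\pm1$. For large $N$, there are $\gg N^{4/5}$ isomorphism classes of semistable elliptic curves over $\Q$ with conductor at most $N$ and root number $\sigma$.
\end{cor}

\begin{proof}
Let $\mathcal F$ be the large family of cubic forms with
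\[
c_0\equiv4\pmod 8,\qquad c_1\equiv c_2\equiv0\pmod4,\qquad c_3\equiv1\pmod4,
\]
and with $p^2\nmid c_0D(f)$ for all odd $p$. Apply Theorem~\ref{thm:large} with $\kappa=\mu/16$, $H=H_0$ and $R=\{f\in B:c_0\geq X/2\}$. We obtain $\gg X^4$ forms $f\in\mathcal F\cap R$ with root number $\sigma$.

Take one such form. Replacing $y$ by $2y+1$ gives an integral equation $y^2+y=ax^3+bx^2+cx+d$ with $a$ odd. So $C_f$ has good reduction at $2$. The curve also has the monic model
\[
y^2=F_f(x)=x^3+c_1x^2+c_0c_2x+c_0^2c_3,
\]
where $F_f$ has discriminant $c_0^2D(f)$. At each odd prime dividing $c_0D(f)$, this model is minimal and has multiplicative reduction. Thus $C_f$ is semistable, with conductor at most $|c_0D(f)|\ll X^5$.

It remains to show that each curve arises from $O(1)$ forms. We have $v_2(c_0)=2$ and $v_2(D(f))=4$, and the odd part of $c_0D(f)$ is squarefree. So the minimal discriminant determines $c_0$ and $|D(f)|$. Suppose that $f$ and $f^*$ give isomorphic curves. The discriminants of their monic models then have the same absolute value, whence $F_{f^*}(x)=F_f(x+k)$ for some $k\in\Q$. Both cubics are monic and integral, so $k\in\Z$. Modulo each odd prime $p\mid c_0$, both have their multiple root at $0$, so $p\mid k$. Hence $k$ is divisible by $c_0/4\geq X/8$. On the other hand, $3k=c_1^*-c_1=O(X)$. This leaves $O(1)$ choices for $k$, and so for $f^*$.

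Taking $X$ to be a small constant multiple of $N^{1/5}$ completes the proof.
\end{proof}

\end{document}
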